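# The ascending chain condition for $F$-pure thresholds with varying coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sato proved the ascending chain condition (ACC) for $F$-pure thresholds on pairs of bounded embedding dimension whose Cartier index is bounded and prime to $p$. We extend this to any bounded index, and to non-$\mathbb Q$-Gorenstein pairs whose anticanonical algebra is generated in bounded degree. Only the dimension and multiplicity of the ring need be bounded. We also let boundary coefficients vary in an infinite set $I$ of rational numbers, and determine exactly for which $I$ the ACC holds. In contrast with characteristic zero, the descending chain condition on $I$ is not sufficient, even in the plane. The additional condition is that the accumulation points of $I$ have almost periodic base $p$ expansions.

## 1. Introduction

Fix a prime $p$. A *pair* $(R,\Delta)$ consists of an $F$-finite normal Noetherian local ring $(R,\mathfrak m)$ of characteristic $p$ and an effective $\mathbb Q$-Weil divisor $\Delta$. As in [Sa2], a triple $(R,\Delta,\mathfrak a^t)$ is *sharply $F$-pure* if there are $h\ge1$ and $\varphi\in\operatorname{Hom}_R(F^h_*R(\lceil (p^h-1)\Delta\rceil),R)$ with $\varphi(F^h_*\mathfrak a^{\lceil t(p^h-1)\rceil})=R$. For a sharply $F$-pure pair and a proper ideal $\mathfrak a$, the supremum of such $t$ is the *$F$-pure threshold* $\operatorname{fpt}(R,\Delta;\mathfrak a)$.

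### Previous results

In characteristic zero, Hacon, McKernan and Xu [HMX] proved the ACC for log canonical thresholds in fixed dimension, with coefficients in any set satisfying the descending chain condition (DCC).

In characteristic $p$, Blickle, Mustaţă and Smith [BMS] conjectured the ACC on regular rings of fixed dimension. Sato [Sa1] proved this, and also treated tame quotient singularities and fixed strongly $F$-regular pairs of index prime to $p$. The strongest general result I know of is the following.

> **Theorem** (Sato [Sa2]). Fix $N$ and $e$. The thresholds $\operatorname{fpt}(R,\Delta;\mathfrak a)$, where $(R,\Delta)$ is sharply $F$-pure, $R$ has embedding dimension at most $N$, and $(p^e-1)(K_R+\Delta)$ is Cartier, satisfy the ACC.

Here the coefficients of $\Delta$ lie in a finite subset of $\mathbb Z_{(p)}$.

Rationality of the threshold is known for strongly $F$-regular pairs that are log $\mathbb Q$-Gorenstein [ST2] or have finitely generated anticanonical algebra [CEMS]. It is also known for sharply $F$-pure pairs of index prime to $p$ [Sa2]. On general non-$\mathbb Q$-Gorenstein rings, $F$-jumping numbers can be irrational [Aj].

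### New results

Write $R(D)=R(\lfloor D\rfloor)$ for a $\mathbb Q$-divisor $D$.

**Definition 1.1.** A pair $(R,B)$ satisfies $(\mathrm A_r)$ if $rB$ is integral and $\bigoplus_{n\ge0}R(-nr(K_R+B))$ is a finite module over its subalgebra generated in degree one.

This holds if $r(K_R+B)$ is Cartier. It holds for some $r$ whenever the anticanonical algebra $\bigoplus_n R(-n(K_R+B))$ is finitely generated. It persists when $r$ is replaced by a multiple, and when $c\operatorname{div}f$ with $rc\in\mathbb Z$ is added to $B$.

For $I\subseteq\mathbb Q\cap(0,1]$, let $\operatorname{FPT}(d,\rho,r,I)$ be the set of all $\operatorname{fpt}(R,\Delta;\mathfrak a)$ such that:

* $(R,\Delta)$ is sharply $F$-pure and $\mathfrak a$ is a proper ideal;
* $R$ has dimension at most $d$ and multiplicity at most $\rho$;
* $\Delta=B+\sum_{i=1}^k c_iD_i$, where $(R,B)$ satisfies $(\mathrm A_r)$, $k\geq 0$ is arbitrary, $c_i\in I$, and the $D_i$ are effective Cartier divisors.

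**Definition 1.2.** An infinite word is *almost periodic* if every block that occurs in it infinitely often occurs with bounded gaps. A vector $c\in(0,1]^k$ is *almost periodic in base $p$* if the sequence of digit vectors of its non-terminating base $p$ expansion is almost periodic.

Rational vectors are almost periodic. So are some irrational numbers, such as the number whose digits form the Thue–Morse sequence.

**Theorem A.** *For $I\subseteq\mathbb Q\cap(0,1]$, the following are equivalent.*

1. *$\operatorname{FPT}(d,\rho,r,I)$ satisfies the ACC for all $d,\rho,r$.*
2. *$I$ satisfies the DCC, and every finite tuple of accumulation points of $I$ is almost periodic in base $p$.*

*If (2) fails, the ACC already fails on a fixed regular local ring. If $I$ satisfies the DCC and has only rational accumulation points, the closure of $\operatorname{FPT}(d,\rho,r,I)$ is contained in $\mathbb Q$.*

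An $F$-pure local ring of dimension $d$ and embedding dimension $N$ has multiplicity at most $\binom Nd$ [HW]. So Sato's theorem is contained in the case $I=\emptyset$, $r=p^e-1$. Theorem A goes further in three ways:

* The index may be divisible by $p$.
* The divisor $K_R+\Delta$ need not be $\mathbb Q$-Cartier.
* The coefficients may have unbounded denominators, as for the standard set $\{1-1/n:n\ge2\}$, and the condition on them is optimal.

The failure of the ACC for general DCC sets is visible in dimension two.

**Theorem B.** *For every $p$ there is a DCC set $I\subset\mathbb Q\cap(0,1)$, with one accumulation point, such that the thresholds*
$$\operatorname{fpt}\big(\overline{\mathbb F}_p[[y_1,y_2]],\,cD+c'D';\,(g)\big),\qquad c,c'\in I,$$
*do not satisfy the ACC. Here $D$, $D'$ and $\operatorname{div}g$ range over effective divisors supported on lines through the origin.*

Thus the literal $F$-pure analogue of [HMX, Theorem 1.1] is false.

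**Corollary C.**

1. *If $(R,\Delta)$ is sharply $F$-pure with finitely generated anticanonical algebra, then $\operatorname{fpt}(R,\Delta;\mathfrak a)$ is rational. This applies whenever $K_R+\Delta$ is $\mathbb Q$-Cartier, of any index.*
2. *Let $I$ satisfy condition (2) of Theorem A, and fix the dimension. The ACC holds for thresholds on sharply $F$-pure pairs $(R,\sum c_iD_i)$ with $c_i\in I$ in each of the following cases:*
   * *$R$ is a complete intersection and the $D_i$ are effective Cartier divisors;*
   * *$R$ is a tame quotient singularity and the $D_i$ are effective Weil divisors.*

By a tame quotient singularity we mean a ring $R$ with a finite extension $R\subseteq A$ that is étale in codimension one and splits as a map of $R$-modules, where $A$ is regular local.

We do not settle the ACC in fixed dimension with no bound on $\rho$ or $r$.

### Method and credit

We use ultraproducts, as do [BMS, Sa1, Sa2]. Following an idea of [Sa1], we transfer a stabilization statement from the limit to the approximating sequence. Here the transfer is a short Nakayama argument, in a topology that requires a bound only on ranks of modules (Section 5).

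The stabilization statement is a version of the Hartshorne–Speiser–Lyubeznik theorem along a minimal subshift (Section 3). Its proof adapts Gabber's argument [Ga, Lemma 13.1]. Section 6 combines it with an argument in the spirit of the discreteness proof of [BSTZ]. Definition 1.2 follows [MSU].

The counterexamples in Section 7 use a parameter whose degree over a finite field controls when a Frobenius computation degenerates. This phenomenon is familiar from Monsky's work [Mo].

## 2. Preliminaries

### The trace

Let $\mathcal K=\operatorname{Frac}R$ and fix a canonical divisor $K$. An additive map $\theta$ is *$p^{-1}$-linear* if $\theta(a^pb)=a\theta(b)$.

By duality there is a $p^{-1}$-linear map $\operatorname{Tr}:\mathcal K\to\mathcal K$ with the following property. For Weil divisors $D,E$, the elements of $\operatorname{Hom}_R(F^h_*R(E),R(D))$ are exactly the maps $\operatorname{Tr}^h(a\,\cdot)$ with $a\in R((1-p^h)K+p^hD-E)$. Thus $(R,\Delta,\mathfrak a^t)$ is sharply $F$-pure if and only if
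$$\operatorname{Tr}^h\big(\mathfrak a^{\lceil t(p^h-1)\rceil}R((1-p^h)(K+\Delta))\big)=R\tag{2.1}$$
for some $h\ge1$. By composing maps, (2.1) then holds for every multiple of $h$.

Non-positive powers of an ideal mean $R$. If $\mathfrak c$ has $d$ generators and $Q$ is a power of $p$, the pigeonhole principle gives, for $n\ge0$,
$$\mathfrak c^{n+Q}=\mathfrak c^{[Q]}\mathfrak c^n\ \text{ if } n+Q>d(Q-1),\qquad \mathfrak c^{Qn}\subseteq(\mathfrak c^{n-d+1})^{[Q]}.\tag{2.2}$$
The first formula also holds for fractional ideals.

### Standard reductions

We may replace $R$ by the completion of $R[T]_{\mathfrak mR[T]}$. This extension is faithfully flat with regular fibres. It preserves normality, dimension, multiplicity, canonical modules, the modules $R(D)$, and $(\mathrm A_r)$.

It also preserves thresholds, because the ideal on the left of (2.1) commutes with localization, completion and adjoining a variable. For the last point, use
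$$F^h_*(M[T])=\bigoplus_{0\le i<p^h}(F^h_*M\otimes_RR[T])\,T^{i/p^h}.$$

So assume that $R$ is complete, of dimension $d\ge1$, with infinite residue field. Then every nonzero proper ideal has a reduction with $d$ generators. If $\mathfrak a'$ is a reduction of $\mathfrak a$, then $\mathfrak a^{n+n_0}\subseteq\mathfrak a'^{\,n}$ for a fixed $n_0$ and all $n$. Taking $h$ large in (2.1) shows that $\mathfrak a$ and $\mathfrak a'$ have the same threshold. By (2.2), all thresholds are at most $d$.

If $(R,\sum c_i\operatorname{div}f_i)$ is sharply $F$-pure and all $f_i\in\mathfrak m$, then (2.1) gives
$$\textstyle\sum c_i\le\operatorname{fpt}(R,0;\mathfrak m)\le d.\tag{2.3}$$

Finally, a coefficient field $\kappa$ and a minimal reduction of $\mathfrak m$ give a finite extension $\kappa[[T_1,\dots,T_d]]\subseteq R$ whose rank is the multiplicity of $R$.

### Words

Alphabets are finite. For a word $w=w_1w_2\cdots$, write $w|n$ for its prefix of length $n$ and $\sigma w=w_2w_3\cdots$ for its shift.

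A *subshift* is a nonempty closed $\sigma$-stable set of infinite words. Its *blocks* are the finite words occurring in its elements. Every subshift contains a minimal one. In a minimal subshift, each block occurs in every sufficiently long block.

For a subshift $Y$, let $Y^{[n]}\supseteq Y$ be the set of infinite words all of whose blocks of length $n$ are blocks of $Y$.

Let $\omega(w)$ be the subshift of limit points of $(\sigma^lw)_l$. Its blocks are those occurring infinitely often in $w$. For each $n$ we have $\sigma^lw\in\omega(w)^{[n]}$ for all large $l$. If $w$ is almost periodic, then $\omega(w)$ is minimal.

For a word $x$ of length $n$ whose letters are digits or digit vectors, put $[x]=\sum_jx_jp^{n-j}$. For real $s>0$, put $\nu_n(s)=\lceil p^ns\rceil-1$. If $z$ is the sequence of digits after the point in the non-terminating expansion of $s$, then
$$\nu_n(s)=\nu_0(s)p^n+[z|n].$$
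Inequalities between vectors are coordinatewise.

## 3. Stabilization along a minimal subshift

Let $S$ be a Noetherian ring of characteristic $p$, not necessarily $F$-finite, and let $L$ be a finite $S$-module. An *operator* $\Psi$ on $L$ is a finite family of $p^{-1}$-linear endomorphisms $\theta$. It acts on submodules by $\Psi V=\sum_\theta\theta(V)$.

Given an operator $\Psi_\alpha$ for each letter $\alpha$, put $\Psi_u=\Psi_{u_1}\cdots\Psi_{u_n}$ for a word $u$ of length $n$. Note that $\Psi_{uv}L\subseteq\Psi_uL$.

**Lemma 3.1.** *For every minimal subshift $Y$ there is $n_0$ such that*
$$\Psi_{y|n}L=\Psi_{y|n_0}L\qquad\text{for all } y\in Y^{[n_0+1]}\text{ and } n\ge n_0 .$$

*Proof.* Write $L_u=\Psi_uL$. Let $J_n$ be the intersection of the ideals $\operatorname{Ann}(L_u/L_{u\alpha})$ over all blocks $u\alpha$ of $Y$ of length $n+1$.

It suffices to find $n_0$ with $J_{n_0}=S$. Indeed, we then get $L_{y|(n+1)}=L_{y|n}$ by applying $\Psi_{y|(n-n_0)}$ to an equality $L_{u\alpha}=L_u$.

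If $aV\subseteq V'$, then $a\Psi_\alpha V=\Psi_\alpha(a^pV)\subseteq\Psi_\alpha V'$. Hence $J_n\subseteq J_{n+1}$, and there is $n_1\ge1$ such that $J_n=J$ is constant for $n\ge n_1$.

Suppose $J\ne S$. A $p^{-1}$-linear map localizes by $\theta(b/a)=\theta(a^{p-1}b)/a$, compatibly with images. Localizing at a minimal prime of $J$, we may assume that $S$ is local and $S/J$ has finite nonzero length.

We claim that $a^2L_u\subseteq L_{uv}$ whenever $a\in J$, $|u|=n_1$, and $uv$ is a block of $Y$. Use induction on $|v|$. For $v$ nonempty, write $uv=\alpha u'v'$ with $|u'|=n_1$. Then
$$a^2L_u\subseteq aL_{\alpha u'}=\Psi_\alpha(a^pL_{u'})\subseteq\Psi_\alpha L_{u'v'}=L_{uv}.$$

The elements $a^2$, $a\in J$, generate an ideal of finite colength. So the lengths of these modules $L_u/L_{uv}$ are bounded. Choose a block $b=uv$ for which the length is maximal. Then $L_{bv'}=L_b$ whenever $bv'$ is a block of $Y$.

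By minimality, every sufficiently long block $u''$ has the form $u_1bu_2$. If $u''\alpha$ is also a block, then $L_{u''}=\Psi_{u_1}L_b=L_{u''\alpha}$. Thus $J_n=S$ for large $n$, a contradiction. ∎

**Lemma 3.2.** *Let $Y$ be a minimal subshift, let $\pi$ be a letter-to-letter map, and put $X=\pi(Y)$. For every $n_1\geq1$ there is $n_2\ge n_1$ with the following property. If $x\in X^{[n_2]}$ and $b$ is a block of $Y$ with $\pi(b)=x|n_2$, then some $y\in Y^{[n_1]}$ satisfies $\pi(y)=x$ and $y|n_1=b|n_1$.*

*Proof.* Let $\mathcal V$ be the set of blocks of $Y$ of length $n_1$. For a finite word $u$, consider the words of length $|u|+n_1$ whose blocks of length $n_1$ all lie in $\mathcal V$ and whose image under $\pi$ begins with $u$. Let $P(u)\subseteq\mathcal V$ be the set of their prefixes of length $n_1$.

Then $P(\emptyset)=\mathcal V$. Moreover, $v\in P(\alpha u)$ if and only if $\pi(v_1)=\alpha$ and some $v'\in P(u)$ begins with $v_2\cdots v_{n_1}$.

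Hence the span of $P(u)$ in $\mathbb F_p^{\mathcal V}$ is $\Psi_u(\mathbb F_p^{\mathcal V})$, for operators $\Psi_\alpha$ consisting of matrix units. Apply Lemma 3.1 with $S=\mathbb F_p$ to the minimal subshift $X$. It gives $n'$ such that $P(x|n)=P(x|n')$ for all $x\in X^{[n'+1]}$ and $n\ge n'$.

Take $n_2=n'+n_1$. Then $b|n_1\in P(x|n')=P(x|n)$ for all $n\ge n'$, and compactness gives $y$. ∎

## 4. Encoding sharp $F$-purity by finitely many operators

Let $R$ be complete of dimension $d\ge1$ with infinite residue field, and let $(R,B)$ satisfy $(\mathrm A_r)$. Fix nonzero $f_1,\dots,f_k\in R$ and a proper ideal $\mathfrak a$ with $d$ generators. Put
$$\Sigma=\{0,\dots,p-1\}^k,\qquad \Lambda=\Sigma\times\{0,\dots,p-1\}.$$
We use multi-index notation $f^\alpha=\prod f_i^{\alpha_i}$.

**Proposition 4.1.** *There exist the following data:*

* *a finite $R$-module $L$ of rank at most $(d+1)^2r$, and a linear map $\operatorname{pr}:L\to R$;*
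* *submodules $L(x,N)\subseteq L$, indexed by finite words $x$ over $\Sigma$ and integers $N\ge0$;*
* *operators $\Psi_{(\alpha,\beta)}$ on $L$ for $(\alpha,\beta)\in\Lambda$, and a finite family $\Theta$ of linear endomorphisms of $L$.*

*The families $\Psi_{(\alpha,\beta)}$ and $\Theta$ are indexed by sets depending only on $p,d,r$ and the letter. For $x$ of length $n$, the following hold.*

1. *$L(\emptyset,0)=L$, and $L(x,N)$ decreases as $N$ increases.*
2. *$\Psi_{(\alpha,\beta)}L(x,N)=L(\alpha x,\beta p^n+N)$ and $\Theta L(x,N)=L(x,N+p^n)$.*
3. *Let $\Delta=B+\sum c_i\operatorname{div}f_i$ with $c\in\mathbb Q_{\ge0}^k$. If $(R,\Delta,\mathfrak a^t)$ is sharply $F$-pure, $p^nc>[x]$ and $p^nt>N$, then $\operatorname{pr}L(x,N)=R$.*
4. *With $\Delta$ as in (3), if $\operatorname{pr}L(x,N)=R$ and $p^nc\le[x]$, then $(R,\Delta)$ is sharply $F$-pure and $\operatorname{fpt}(R,\Delta;\mathfrak a)\ge(N-d)/p^n$.*

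*Proof.* **The modules $M_j$.** Put $\mathcal S_j=R(-j(K+B))$. Choose a reduction $\mathfrak b$ of the fractional ideal $\mathcal S_r$ with $d$ generators. By $(\mathrm A_r)$, the algebra $\bigoplus_n\mathcal S_{nr}$ is finite over $\bigoplus_n\mathfrak b^n$.

For $0\le i<r$, the module $\bigoplus_n\mathcal S_{i+nr}$ embeds in $\bigoplus_n\mathcal S_{nr}$ by multiplication with a nonzero element of $\mathcal K$, so it is finite too. Hence there is $j_0$ with $\mathcal S_{j+r}=\mathfrak b\mathcal S_j$ for all $j\ge j_0$.

Choose $l_0\ge1$ with $p^{l_0}>j_0$. For $j\ge1$ define
$$M_j=\sum_{l\ge l_0}\operatorname{Tr}^l(\mathcal S_{jp^l-1}).$$
Since $\mathcal S_{jp^l-1}\subseteq R((1-jp^l)K)$, we have $M_j\subseteq R((1-j)K)$. So $M_j$ is finite of rank one, and $M_1\subseteq R$. By definition, $\operatorname{Tr}(M_{pj})\subseteq M_j$.

Let $j\ge dr$, let $Q\ge p^{l_0}$ be a power of $p$, and put $j_1=(j-(d-1)r)Q-1\ge j_0$. By (2.2),
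$$\mathcal S_{(j+r)Q-1}=\mathfrak b^{dQ}\mathcal S_{j_1}=\mathfrak b^{[Q]}\mathfrak b^{(d-1)Q}\mathcal S_{j_1}=\mathfrak b^{[Q]}\mathcal S_{jQ-1}.$$
Taking $Q=p^{n+l}$, applying $\operatorname{Tr}^l$ and summing over $l$ gives
$$M_{(j+r)p^n}=\mathfrak b^{[p^n]}M_{jp^n}\qquad(j\ge dr,\ n\ge0).\tag{4.1}$$

**The modules $L(x,N)$.** For $x$ of length $n$, $i\ge0$ and $j\ge1$, set
$$E_{i,j}(x,N)=\operatorname{Tr}^n\big(f^{[x]}\,\mathfrak a^{N+ip^n-d}\,M_{jp^n}\big)\subseteq M_j .$$
By (2.2) and (4.1),
$$E_{i+1,j}=\mathfrak aE_{i,j}\quad(i\ge d),\qquad E_{i,j+r}=\mathfrak bE_{i,j}\quad(j\ge dr).\tag{4.2}$$
Directly from the definition,
$$\begin{aligned}E_{i,j}(\alpha x,\beta p^n+N)&=\operatorname{Tr}\big(f^\alpha E_{pi+\beta,\,pj}(x,N)\big),\\ E_{i,j}(x,N+p^n)&=E_{i+1,j}(x,N).\end{aligned}\tag{4.3}$$

Let $(i,j)$ range over $0\le i\le d$ and $1\le j\le(d+1)r$, and put
$$L=\bigoplus_{i,j}M_j,\qquad L(x,N)=\bigoplus_{i,j}E_{i,j}(x,N).$$
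Let $\operatorname{pr}$ be the projection to the summand $(0,1)$. Then (1) is clear.

**The operators.** Given $(i,j)$ in this range and a digit $\beta$, repeated use of (4.2) gives
$$E_{pi+\beta,\,pj}=\mathfrak a^{i''}\mathfrak b^{j''}E_{i',j'},\qquad M_{pj}=\mathfrak b^{j''}M_{j'},$$
with $(i',j')$ in the range. The integers $i',j',i'',j''$ depend only on $i,j,\beta,p,d,r$.

For each $(i,j)$ and each monomial generator $g$ of $\mathfrak a^{i''}\mathfrak b^{j''}$, take the endomorphism of $L$ that projects to the summand $(i',j')$, applies $\operatorname{Tr}(f^\alpha g\,\cdot)$, and includes the result in the summand $(i,j)$. These maps form $\Psi_{(\alpha,\beta)}$.

Define $\Theta$ in the same way. Use the identity map from the summand $(i+1,j)$ to $(i,j)$ for $i<d$, and multiplication by the generators of $\mathfrak a$ on the summands $(d,j)$. Now (2) follows from (4.2) and (4.3).

**Relation with $F$-purity.** We have
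$$\operatorname{pr}L(x,N)=\sum_{l\ge l_0}\operatorname{Tr}^{n+l}\Big(f^{p^l[x]}(\mathfrak a^{N-d})^{[p^l]}\,\mathcal S_{p^{n+l}-1}\Big).\tag{4.4}$$

For (3), take $h=n+l$ satisfying (2.1), so large that $l\ge l_0$, $(p^h-1)c\ge p^l[x]$ and $(p^h-1)t\ge p^lN$. By (2.2), the left side of (2.1) is contained in the $l$-th term of (4.4).

For (4), some term of (4.4) equals $R$, since $R$ is local. That term is contained in the left side of (2.1) for $h=n+l$ and $t=\max(0,N-d)/p^n$. ∎

In particular, let $x$ be an infinite word over $\Sigma$, let $z$ be the digit sequence of a real number $s>0$, and regard $w=(x,z)$ as a word over $\Lambda$. Then
$$L(x|n,\nu_n(s))=\Theta^{\nu_0(s)}\Psi_{w|n}L.\tag{4.5}$$
These modules therefore decrease with $n$.

## 5. Limits of modules of bounded rank

We have not bounded the number of generators of $L$. The following topology makes such a bound unnecessary.

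Let $S=\kappa[[T_1,\dots,T_d]]$ with $\kappa$ an $F$-finite field, and let $\mathfrak n=(T_1,\dots,T_d)$. For a finite $S$-module $L$, put
$$U_j=U_j(L)=\{v\in L:\ \chi(v)\in\mathfrak n^j\text{ for all }\chi\in\operatorname{Hom}_S(L,S)\}.$$
Clearly $\mathfrak n^jL\subseteq U_j$, and linear maps send $U_j$ into $U_j$. We need two further facts.

**(U1)** *Every $p^{-1}$-linear endomorphism $\theta$ of $L$ sends $U_{p(j+d)}$ into $U_j$.*

Let $\Phi$ generate the free rank one $F_*S$-module $\operatorname{Hom}_S(F_*S,S)$. For $\chi\in\operatorname{Hom}_S(L,S)$, adjunction gives $\chi\theta=\Phi\chi'$ with $\chi'\in\operatorname{Hom}_S(L,S)$. By (2.2), $\Phi(\mathfrak n^{p(j+d)})\subseteq\mathfrak n^j$.

**(U2)** *If $S\subseteq R$ is a finite extension with $(R,\mathfrak m)$ local, then $U_1(R)\subseteq\mathfrak m$.*

The set $U_1(R)$ is an ideal of $R$, because $\operatorname{Hom}_S(R,S)$ is an $R$-module. It is proper because $S\to R$ splits, by the direct summand theorem in characteristic $p$ [Ho].

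Fix a non-principal ultrafilter on $\mathbb N$. "Almost all $m$" refers to this ultrafilter, and a star denotes an ultraproduct.

Let $S_m=\kappa_m[[T_1,\dots,T_d]]$ be rings as above, and let $L_m$ be finite $S_m$-modules of bounded rank. Put
$$\bar S=S^*\Big/\bigcap_j\mathfrak n^jS^*\cong\kappa^*[[T_1,\dots,T_d]],\qquad \bar L=L^*\Big/\bigcap_jU_j^* .$$
For submodules $V_m\subseteq L_m$, let $\bar V$ be the image of $V^*$ in $\bar L$. Then $\bigcap_j\bar U_j=0$. Since the kernel of $L^*\to\bar L$ lies in $U_j^*$, Łoś's theorem gives
$$\bar V\subseteq\bar V'+\bar U_j\iff V_m\subseteq V'_m+U_j\ \text{ for almost all }m.\tag{5.1}$$

Sequences of linear maps induce linear maps on these limits. By (U1), the same holds for $p^{-1}$-linear endomorphisms. Thus a sequence of operators with a fixed index set induces an operator on $\bar L$, and $\Psi\bar V=\overline{\Psi V}$.

**Lemma 5.1.** *$\bar L$ is a finite $\bar S$-module.*

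*Proof.* Sequences of functionals $\chi_m:L_m\to S_m$ induce functionals $\chi:\bar L\to\bar S$. By the definition of $U_j$, these separate the elements of $\bar L$.

A determinant $\det(\chi_i(v_j))$ formed from such functionals vanishes when its size exceeds the bound on the ranks. Choose a nonzero determinant $\delta$ of maximal size $a$, formed from $\chi_1,\dots,\chi_a$.

Suppose $\chi_1(v)=\dots=\chi_a(v)=0$. Bordering the determinant by $v$ and any other such $\chi$ gives $\delta\chi(v)=0$. Since $\bar S$ is a domain, $v=0$. So $\bar L$ embeds in $\bar S^a$. ∎

**Proposition 5.2.** *Let operators $\Psi_\alpha$ be given on each $L_m$, with index sets independent of $m$. Let $Y$ be a minimal subshift, and let $n_0$ be given by Lemma 3.1 for $\bar L$. For every $j$, almost all $m$ satisfy*
$$\Psi_{y|n_0}L_m\subseteq\Psi_{y|n}L_m+U_j\qquad\text{for all }y\in Y^{[n_0+1]}\text{ and all }n\ge n_0 .$$

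The point is that the set of $m$ does not depend on $n$.

*Proof.* Only finitely many submodules $\bar V=\Psi_{y|n_0}\bar L$ occur. By Chevalley's lemma, each $\mathfrak n^a\bar L$ contains some $\bar U_i$. By the Artin–Rees lemma, we can therefore choose $i$ with $\bar V\cap\bar U_i\subseteq\mathfrak n\bar V$ for all these $\bar V$. We may enlarge $j$ so that $j\ge p(i+d)$.

By (5.1), almost all $m$ satisfy the following finitely many conditions, where $V=\Psi_{y|n_0}L_m$ and $y\in Y^{[n_0+1]}$:
$$V\cap U_i\subseteq\mathfrak nV+U_j,\qquad V\subseteq\Psi_{y|(n_0+1)}L_m+U_i .$$

Fix such an $m$ and use induction on $n$, the case $n=n_0$ being trivial. Apply $\Psi_{y_1}$ to the assertion for $\sigma y$ and $n$. By (U1),
$$\Psi_{y|(n_0+1)}L_m\subseteq V'+U_i,\qquad\text{where } V'=\Psi_{y|(n+1)}L_m .$$
Hence $V\subseteq V'+U_i$. Since $V'\subseteq V$,
$$V=V'+(V\cap U_i)\subseteq V'+\mathfrak nV+U_j .$$
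Nakayama's lemma gives $V\subseteq V'+U_j$. ∎

## 6. Proof of the ascending chain condition

**Theorem 6.1.** *Let $(R_m,B_m)$ be pairs of bounded dimension and multiplicity satisfying $(\mathrm A_r)$. Let $c\in(0,1]^k$ be almost periodic in base $p$, where $k=0$ is allowed. Let $c_m\in\mathbb Q^k_{\ge0}$ satisfy $c_m<c$ and $c_m\to c$, and put*
$$\Delta_m=B_m+\sum_ic_{m,i}\operatorname{div}f_{m,i},\qquad 0\ne f_{m,i}\in R_m.$$
*Suppose that each $(R_m,\Delta_m)$ is sharply $F$-pure and that $t_m=\operatorname{fpt}(R_m,\Delta_m;\mathfrak a_m)$ converges to $t$.*

*Then $t_m\ge t$ for infinitely many $m$. If $c$ is rational, so is $t$.*

*Proof.* Assume $t>0$. By Section 2, after passing to a subsequence, we may assume that all $R_m$ are complete of the same dimension $d\geq1$, with infinite residue fields, and that each $\mathfrak a_m$ has $d$ generators. Each $R_m$ is finite of bounded rank over a power series ring $S_m$.

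Apply Proposition 4.1 to each $m$, and take limits over the $S_m$ as in Section 5. We obtain $\bar L$, submodules $\bar L(x,N)$, and a map $\operatorname{pr}:\bar L\to\bar R$. They satisfy 4.1(1), 4.1(2) and (4.5).

Call $\bar L(x,N)$ *full* if $\operatorname{pr}\bar L(x,N)=\bar R$. By (5.1) and (U2), this is equivalent to $\operatorname{pr}L_m(x,N)=R_m$ for almost all $m$.

From now on, $x$ is the digit sequence of $c$. Call $s>0$ *good* if $\bar L(x|l,\nu_l(s))$ is full for every $l$. By (4.5), it suffices to check large $l$.

The number $t$ is good by 4.1(3). Good numbers are at most $d$, by 4.1(4) applied to $\Delta=B_m$. Since each $\nu_l$ is left continuous, there is a largest good number $s\ge t$.

Let $z$ be the digit sequence of $s$, and put $w=(x,z)$. Choose a minimal subshift $Y\subseteq\omega(w)$, and let $n_0$ be given by Lemma 3.1 for $Y$ and $\bar L$.

**Claim.** *We have $\sigma^nw\in Y^{[n_0+1]}$ for some $n$. If $c$ is rational, then $s$ is rational.*

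If $s\in\mathbb Z[1/p]$, then $z$ is eventually constant. So $w$ is almost periodic, $Y=\omega(w)$, and the claim holds. In Steps 1–3 we assume $s\notin\mathbb Z[1/p]$, so that $s$ has a unique base $p$ expansion.

**Step 1: uniform constancy to the right.** For $y=(x',z')\in Y^{[n_0+1]}$ and $h\ge0$, put
$$\Gamma_h(y)=\Psi_{y|h}\,\Theta\,\Psi_{(\sigma^hy)|n_0}\bar L .$$
This depends only on $y|(h+n_0)$, and
$$\Gamma_{h+1}(y)=\Psi_{y_1}\Gamma_h(\sigma y).\tag{6.1}$$
By Lemma 3.1 and 4.1(2),
$$\Gamma_h(y)=\bar L\big(x'|l,\ [z'|l]+p^{l-h}\big)\qquad(l\ge h+n_0).\tag{6.2}$$
Thus $\Gamma_h(y)$ increases with $h$. It stabilizes because $\bar L$ is Noetherian.

The sets
$$Y_h=\{y\in Y:\Gamma_{h'}(y)=\Gamma_h(y)\text{ for all }h'\ge h\}$$
are closed, increase with $h$, and cover $Y$. By Baire's theorem, one of them has nonempty interior in $Y$. By minimality, every orbit in $Y$ enters this interior within a bounded time. By (6.1), for $y\in Y$ the condition $\sigma y\in Y_h$ implies $y\in Y_{h+1}$. Hence $Y=Y_{h_0}$ for some $h_0$.

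Put $n_1=h_0+n_0+1$. The equality $\Gamma_{h_0+1}(y)=\Gamma_{h_0}(y)$ depends only on $y|n_1$, so it holds on $Y^{[n_1]}$. Using (6.1) again,
$$\Gamma_h(y)=\Gamma_{h_0}(y)\qquad(y\in Y^{[n_1]},\ h\ge h_0).\tag{6.3}$$

**Step 2: a comparison word.** Let $\pi:\Lambda\to\Sigma$ be the projection. Since $X=\omega(x)$ is minimal and contains $\pi(Y)$, we have $\pi(Y)=X$. Take $n_2$ from Lemma 3.2, and fix a block $b$ of $Y$ of length $n_2$.

There are infinitely many $n$ such that $\sigma^nw$ begins with $b$ and $\sigma^nx\in X^{[n_2]}$. For each of them, Lemma 3.2 gives $y\in Y^{[n_1]}$ with
$$\pi(y)=\sigma^nx,\qquad y|n_1=b|n_1=(\sigma^nw)|n_1 .$$
We choose $y$ to depend only on the word $\sigma^nx$.

**Step 3: $\sigma^nw=y$.** The concatenation $w'=(w|n)\,y$ has the form $(x,z')$. Put
$$N_l=\nu_0(s)p^l+[z'|l],\qquad s'=\lim_l N_l/p^l .$$
Then $N_l\le p^ls'\le N_l+1$. The words $w$ and $w'$ agree in their first $n+n_1$ letters, so $|s-s'|\le p^{-n-n_1}$. By uniqueness of the expansion of $s$, it suffices to show $s'=s$.

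Suppose $s'>s$. For $l\ge n+n_0$, Lemma 3.1 gives
$$\bar L(x|l,N_l)=\Theta^{\nu_0(s)}\Psi_{w'|l}\bar L=\Theta^{\nu_0(s)}\Psi_{w|(n+n_0)}\bar L,$$
which is full. Since $\nu_l(s')\le N_l$, the number $s'$ is good. This contradicts the maximality of $s$.

Suppose $s'<s$. Choose $h\ge h_0$ with $s'+p^{-n-h}<s$. For large $l$ we have $N_l+p^{l-n-h}\le\nu_l(s)$, so $\bar L(x|l,N_l+p^{l-n-h})$ is full. By 4.1(2), (6.2) and (6.3),
$$\begin{aligned}\bar L(x|l,N_l+p^{l-n-h})&=\Theta^{\nu_0(s)}\Psi_{w|n}\Gamma_h(y)\\&=\Theta^{\nu_0(s)}\Psi_{w|n}\Gamma_{h_0}(y)=\bar L(x|l,N_l+p^{l-n-h_0}).\end{aligned}$$
Put $s''=s'+p^{-n-h_0}$. Since $\nu_l(s'')\le N_l+p^{l-n-h_0}$ for large $l$, the number $s''$ is good. But $s''>s$ because $n_1>h_0$, again a contradiction.

Thus $\sigma^nw=y\in Y^{[n_0+1]}$ for each of the infinitely many $n$ of Step 2. If $c$ is rational, two of these $n$ give the same word $\sigma^nx$, hence the same word $\sigma^nw$. Then $w$ is eventually periodic and $s$ is rational. This proves the claim.

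**Step 4: return to $R_m$.** Fix $n$ as in the claim. By (U1), there is $j$ with $\Psi_{w|n}U_j\subseteq U_1$ for every $m$. By Proposition 5.2, almost all $m$ satisfy
$$\Psi_{w|(n+n_0)}L_m\subseteq\Psi_{w|l}L_m+U_1\qquad\text{for all }l\ge n+n_0 .$$
Apply $\operatorname{pr}\circ\,\Theta^{\nu_0(s)}$. Since $s$ is good, (4.5) and (U2) show that almost all $m$ satisfy
$$\operatorname{pr}L_m(x|l,\nu_l(s))=R_m\qquad\text{for all } l\ge n+n_0 .$$

Fix such an $m$. Since $c_m<c$, we have $p^lc_m\le[x|l]$ for large $l$. So 4.1(4) gives $t_m\ge(\nu_l(s)-d)/p^l$. Letting $l\to\infty$, we obtain $t_m\ge s\ge t$ for almost all $m$. In particular $s=t$, and both assertions follow. ∎

**Proof of (2)⇒(1) and of rationality in Theorem A.** The set $\operatorname{FPT}(d,\rho,r,I)$ is bounded. Take a convergent sequence $t_m\to t$ in it, with boundaries $B_m+\sum_ic_{m,i}D_{m,i}$. Discard the divisors $D_{m,i}$ that are zero.

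By (2.3) and the DCC, the number of remaining terms is bounded. Pass to a subsequence on which this number is constant and each sequence $(c_{m,i})_m$ is either constant or strictly increasing.

Absorb the terms with constant coefficient into $B_m$, replacing $r$ by a fixed multiple. The other coefficients increase to accumulation points of $I$. Theorem 6.1 now shows that $(t_m)$ is not strictly increasing. It also shows that $t$ is rational if the accumulation points of $I$ are rational. ∎

**Proof of Corollary C.** Part (1) is the rationality statement with $I=\emptyset$.

An $F$-pure normal complete intersection of dimension $d$ has embedding dimension at most $2d$ [Sa2, §4], hence bounded multiplicity. Apply Theorem A with $B=0$ and $r=1$.

For a tame quotient singularity $R\subseteq A$, let $\Delta_A$ be the pullback of $\Delta$. Since the extension is étale in codimension one, rounding commutes with pullback, and a map witnessing sharp $F$-purity of $(R,\Delta,\mathfrak a^t)$ extends to one for $(A,\Delta_A,(\mathfrak aA)^t)$; see [ST1].

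Conversely, since $A$ is local, a witness on $A$ can be modified by multiplications to send an element of $\mathfrak a^{\lceil t(p^h-1)\rceil}$ to $1$. Composing it with a splitting $A\to R$ gives a witness on $R$. So the thresholds agree, and Theorem A applies to the regular rings $A$. ∎

## 7. Necessity of almost periodicity

In this section $\kappa=\overline{\mathbb F}_p$, and $(A,\mathfrak m)$ is a power series ring over $\kappa$.

**Lemma 7.1.** *Let $0\ne W\in A$, let $Q>1$ be a power of $p$, let $N\geq0$ be an integer, and let $\mathfrak a$ be a proper ideal with $\mu$ generators.*

1. *If $W\mathfrak a^N\not\subseteq\mathfrak m^{[Q]}$ and $0\le\Delta\le\frac1Q\operatorname{div}W$, then $(A,\Delta)$ is sharply $F$-pure and $\operatorname{fpt}(A,\Delta;\mathfrak a)\ge N/Q$.*
2. *Suppose that all coefficients of $\frac1Q\operatorname{div}W$ are less than $1$. If $\Delta\ge\frac1Q\operatorname{div}W$ and $\operatorname{fpt}(A,\Delta;\mathfrak a)>N/Q$, then $W\mathfrak a^{N-\mu+1}\not\subseteq\mathfrak m^{[Q]}$.*

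*Proof.* On $A$, condition (2.1) is Fedder's criterion [Fe]:
$$A(-\lceil(p^h-1)\Delta\rceil)\,\mathfrak a^{\lceil t(p^h-1)\rceil}\not\subseteq\mathfrak m^{[p^h]}.$$
For (1), take $p^h=Q$.

For (2), the criterion holds for some $t>N/Q$ and arbitrarily large $p^h=QQ'$. The hypothesis on the coefficients gives $\lceil(p^h-1)\Delta\rceil\ge Q'\operatorname{div}W$. Hence $W^{Q'}\mathfrak a^{Q'N}\not\subseteq\mathfrak m^{[QQ']}$, and (2.2) finishes the proof. ∎

### Polynomials that detect gaps

Let $P,q>1$ be powers of $p$, and let $\lambda\in\kappa^\times$. Put
$$\begin{aligned}
G&=(y_1y_2)^{P-2}(y_2+\lambda y_1),\\
g_0&=(y_1y_2)^{q-1}(y_1^{q-1}+y_2^{q-1}),\\
g_1&=(y_1y_2)^{q-2}(y_2+\lambda y_1)(y_2^q-\lambda y_1^q).
\end{aligned}$$
For $\varepsilon\in\{0,1\}^n$, put
$$H_\varepsilon=G^{q^n}\prod_{j=1}^ng_{\varepsilon_j}^{\,q^{n-j}}.$$
Let $j_1<\dots<j_a$ be the positions of the ones in $\varepsilon$, and set $j_0=0$. The *gaps* of $\varepsilon$ are the numbers $j_i-j_{i-1}$ for $1\le i\le a$.

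**Lemma 7.2.** *We have $H_\varepsilon\in(y_1,y_2)^{[Pq^n]}$ if and only if some gap of $\varepsilon$ is divisible by $[\mathbb F_q(\lambda):\mathbb F_q]$.*

*Proof.* Put $Q=Pq^n$. We show by induction that, modulo $(y_1,y_2)^{[Q]}$,
$$H_\varepsilon\equiv \zeta_\varepsilon\,(y_1y_2)^{Q-2}\big(y_2+\lambda^{q^{n-j_a}}y_1\big)$$
for some $\zeta_\varepsilon\in\kappa$, with $\zeta_\emptyset=1$.

Put $\eta=\lambda^{q^{n+1-j_a}}$. Modulo $(y_1,y_2)^{[qQ]}$ we have
$$H_\varepsilon^q\equiv\zeta_\varepsilon^q(y_1y_2)^{qQ-2q}(y_2^q+\eta y_1^q).$$
Multiply by $g_0$ or $g_1$, and discard the monomials with an exponent at least $qQ$. This gives
$$\begin{aligned}H_{\varepsilon0}&\equiv\zeta_\varepsilon^q\,(y_1y_2)^{qQ-2}(y_2+\eta y_1),\\ H_{\varepsilon1}&\equiv\zeta_\varepsilon^q(\eta-\lambda)\,(y_1y_2)^{qQ-2}(y_2+\lambda y_1).\end{aligned}$$
This completes the induction. It also shows that $\zeta_\varepsilon=0$ exactly when $\lambda^{q^l}=\lambda$ for some gap $l$. ∎

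### Proof of Theorem B

Take $P=q=p$ and $A=\kappa[[y_1,y_2]]$. Let $\varepsilon_j=1$ exactly when $j$ is a triangular number $n_\ell=\ell(\ell+1)/2$. The successive gaps are then $1,2,3,\dots$. Put
$$a_n=\sum_{j=1}^n(1-\varepsilon_j)p^{-j-1},\qquad b_n=\sum_{j=1}^n\varepsilon_jp^{-j-1},$$
and $I=\{1/p\}\cup\{a_n:n\ge2\}$. This is a DCC set with one accumulation point.

For $\ell\ge2$, choose $\lambda$ of degree $\ell$ over $\mathbb F_p$. Write $n=n_\ell$, and set
$$\Delta_\ell=\tfrac1p\operatorname{div}G+a_n\operatorname{div}g_0 .$$
Note that $a_n=a_{n-1}$. By Lemma 7.2,
$$H_{\varepsilon|(n-1)}\notin\mathfrak m^{[p^n]},\qquad H_{\varepsilon|n}\in\mathfrak m^{[p^{n+1}]}.$$

The first statement implies that the coefficients of $\Delta_\ell$ are less than $1$. By Lemma 7.1(1), it also implies that $(A,\Delta_\ell)$ is sharply $F$-pure and that $g_1$ has threshold at least $b_{n-1}$. The second statement and Lemma 7.1(2) show that this threshold is at most $b_n$. Thus
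$$b_{n_\ell-1}\le\operatorname{fpt}(A,\Delta_\ell;(g_1))\le b_{n_\ell}.$$
These thresholds converge to $\lim b_n$ and are all strictly smaller than it. So the ACC fails. The polynomials $G,g_0,g_1$ are binary forms, so their divisors are supported on lines through the origin. ∎

### Proof of (1)⇒(2) in Theorem A

If $I$ fails the DCC, then the thresholds $\operatorname{fpt}(\kappa[[u]],c\operatorname{div}u;(u))=1-c$, for $c\in I$, fail the ACC.

So assume that $I$ satisfies the DCC and that some tuple $c=(c_1,\dots,c_k)$ of accumulation points is not almost periodic. Each $c_i$ is a limit of elements of $I$ from below. Coordinates in $\mathbb Z[1/p]$ have eventually constant digits, so we may delete them and assume there are none.

Some block occurs in the expansion of $c$ infinitely often with unbounded gaps. Extending it if necessary, we may assume it has length $e\ge2$. Infinitely many of its occurrences start in a single residue class modulo $e$.

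Put $q=p^e$. We can therefore choose a power $P>1$ of $p$ and write
$$Pc=\iota+\gamma,\qquad\iota\in\{0,\dots,P-1\}^k,\quad\gamma\in(0,1)^k,$$
so that some letter $\alpha^*$ occurs infinitely often, with unbounded gaps, in the base $q$ expansion $x=x_1x_2\cdots$ of $\gamma$.

From now on, $[\,\cdot\,]$ is taken in base $q$, and $\mathbf 1=(1,\dots,1)$. For $\alpha\in\{0,\dots,q-1\}^k$, let $\varepsilon(\alpha)=1$ if $\alpha=\alpha^*$, and $\varepsilon(\alpha)=0$ otherwise.

**The construction.** Let $\ell$ be a gap of $\varepsilon(x)$; it can be taken arbitrarily large. Choose $\lambda\neq0$ of degree $\ell$ over $\mathbb F_q$. By Lemma 7.2 there is a least $n_1$ with
$$H_{\varepsilon(x|n_1)}\in(y_1,y_2)^{[Pq^{n_1}]},$$
and $n_1\ge\ell$.

In $A=\kappa[[y_1,y_2,u_1,\dots,u_k,v_1,\dots,v_k,z]]$, put $C=2kq$ and
$$\begin{aligned}
\tilde G&=G\,u^{(P-1)\mathbf 1-\iota}(v_1\cdots v_kz)^{P-1},\\
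g&=z+\sum_{\alpha}u^{(q-1)\mathbf 1-\alpha}v^\alpha g_{\varepsilon(\alpha)},\\
B&=\tfrac1P\operatorname{div}\tilde G+\tfrac1{P(q-1)}\operatorname{div}g,\\
\mathfrak a&=(v_1^C,\dots,v_k^C,z).
\end{aligned}$$
Let $\tau=1+\frac1C\sum_i(1-\gamma_i)$. For $c'\in I^k$ with $c'\le c$, put $\Delta=B+\sum c_i'\operatorname{div}u_i$.

We will show that $(A,\Delta)$ is sharply $F$-pure and that, for $c'$ close enough to $c$, the threshold $t=\operatorname{fpt}(A,\Delta;\mathfrak a)$ satisfies
$$\tau-(2k+1)q^{1-n_1}\le Pt<\tau.\tag{7.1}$$
Letting $\ell\to\infty$ then shows that $\operatorname{FPT}(2k+3,1,P(q-1),I)$ fails the ACC.

For $n\ge0$, write $Q=Pq^n$ and $\nu=[x|n]=\lfloor q^n\gamma\rfloor$, and put
$$W_n=\tilde G^{\,q^n}\,u^{q^n\iota+\nu}\prod_{j=1}^ng^{q^{n-j}} .$$
Expanding the product writes $W_n$ as a sum of terms indexed by words $\beta$ of length $n$. The letter $\beta_j$ is either a digit vector $\alpha$ or a symbol $*$, according to whether the $\alpha$-summand or the summand $z$ of $g$ is chosen in the $j$-th factor.

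**The lower bound.** Take $n=n_1-1$, and multiply $W_n$ by the monomial $M=v^{(q^n-1)\mathbf 1-\nu}z^{q^n-1}$.

Modulo $\mathfrak m^{[Q]}$, the exponent of $z$ kills every term whose word contains $*$. For any other surviving term, the exponents of $u$ force $[\beta]\ge\nu$, and those of $v$ force $[\beta]\le\nu$. Hence, modulo $\mathfrak m^{[Q]}$,
$$W_nM\equiv(u_1\cdots u_kv_1\cdots v_kz)^{Q-1}H_{\varepsilon(x|n)}\not\equiv0 .$$
Moreover $M\in\mathfrak a^N$, where
$$N=q^n-1+\sum_i\lfloor(q^n-1-\nu_i)/C\rfloor\ge q^n\tau-(2k+1).$$

The elements $g,u_1,\dots,u_k$ are part of a regular system of parameters. So $W'=(gu_1\cdots u_k)^{Q'-1}\notin\mathfrak m^{[Q']}$ for every power $Q'$ of $p$. Flatness of Frobenius gives
$$(W_nM)^{Q'}W'\notin\mathfrak m^{[QQ']}.$$

For large $Q'$ we have $1-1/Q'\ge1/(q-1)$ and $\nu_i+1-1/Q'\ge q^n\gamma_i$ for all $i$. These inequalities imply
$$\Delta\le\tfrac1{QQ'}\operatorname{div}(W_n^{Q'}W').$$
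By Lemma 7.1(1), the pair $(A,\Delta)$ is sharply $F$-pure and $t\ge N/Q$. This is the lower bound in (7.1).

**The upper bound.** Let $\delta>0$ be the least distance from a coordinate of $\gamma$ to $q^{-n_1}\mathbb Z$. Now choose $n\ge n_1$ with $(k+1)q^{-n}<\delta/C$. Take $c'$ so close to $c$ that $c'\ge(q^n\iota+\nu)/Q$.

Then $\Delta\ge\frac1Q\operatorname{div}W_n$. The coefficients of $\frac1Q\operatorname{div}W_n$ are less than $1$, since $y_1$, $y_2$, $y_2+\lambda y_1$, $u_i$, $v_i$, $z$ and $g$ define distinct prime divisors.

We may assume $t>0$. Apply Lemma 7.1(2) with $N=\lceil Qt\rceil-1$. It yields a word $\beta$ and a monomial $z^{b_0}\prod v_i^{Cb_i}$ with
$$b_0+\dots+b_k\ge Qt-(k+1),$$
such that the product of this monomial and the $\beta$-term of $W_n$ is not in $\mathfrak m^{[Q]}$.

Let $j\in\{0,\dots,n\}$ be the length of the longest prefix of $\beta$ without $*$, and put $\xi=[\beta|j]/q^j$. The exponents of $u$, $v$ and $z$ in the product are at most $Q-1$. This gives, respectively,
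$$\xi_i+q^{-j}>\gamma_i,\qquad Cb_i\le q^n(1-\xi_i),\qquad b_0\le q^n(1-q^{-j-1}).\tag{7.2}$$
The last inequality uses $\beta_{j+1}=*$ if $j<n$, and $b_0\le q^n-1$ if $j=n$. Therefore
$$Pt-(k+1)q^{-n}\le\tau-q^{-j-1}+\sum_{i=1}^k\frac{\gamma_i-\xi_i}{C}.\tag{7.3}$$
By (7.2), each summand on the right is less than $q^{-j-1}/(2k)$. We distinguish two cases.

* Suppose $j<n_1$. Then the right side of (7.3) is at most $\tau-q^{-n_1}/2\le\tau-\delta/C$.
* Suppose $j\ge n_1$. The $\beta$-term is divisible by $H_{\varepsilon(\beta|n_1)}^{\,q^{n-n_1}}$, so $\beta|n_1\ne x|n_1$ by the choice of $n_1$. The first inequality of (7.2) gives $[\beta|n_1]\ge[x|n_1]$. Hence $\xi_i\ge\gamma_i+\delta$ for some $i$, and the right side of (7.3) is again at most $\tau-\delta/C$.

In both cases $Pt<\tau$, by the choice of $n$. This proves (7.1) and completes the proof of Theorem A. ∎
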